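\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{Low-degree hardness of finding independent sets in dense random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that polynomials of degree $o(\log^2 n)$, and more generally algorithms that are stable under noise of rate $1/\log^2 n$, can only find independent sets of size $o(\log n)$ in the random graph $\GG(n,1/2)$. This confirms a conjecture from the 2024 AIM workshop on low-degree methods, which predicted failure at size $0.9\log_2 n$, a size that the greedy algorithm reaches. The order $\log^2 n$ of the degree is optimal. The result follows from a structure theorem: the output of a stable algorithm is a union of two quasirandom sets. The same theorem shows that the largest edge density these algorithms can reach on $\Theta(\log n)$ vertices is exactly $3/4$.
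\end{abstract}

\section{Introduction}

We study the problem of finding a large independent set in the Erd\H{o}s--R\'enyi graph $\GG(n,1/2)$. We encode the graph by a symmetric $n\times n$ matrix $G$ with zero diagonal, where $G_{vw}=+1$ for an edge and $G_{vw}=-1$ for a non-edge. Throughout the paper,
\[
k=\log_2 n\,.
\]
With high probability (whp) as $n\to\infty$, the largest independent set has size $(2+o(1))k$, and the greedy algorithm returns one of size $(1+o(1))k$ \cite{GM75,BE76}. Karp \cite{Kar76} asked whether an efficient algorithm can reach $(1+\eps)k$.

A common way to predict the answer to such a question is to analyze low-degree polynomials. In the framework of \cite{GJW24,Wei22}, an algorithm is a vector $f(G,\omega)\in\R^n$ whose coordinates are polynomials in the entries of $G$, with coefficients depending on an independent seed $\omega$. Its expected squared norm is required to be at most a constant times the size of the desired set, which here means
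\begin{equation}\label{eq:norm}
\E\|f(G,\omega)\|_2^2\le\gamma k
\end{equation}
for some constant $\gamma$. An independent set is then extracted by a rounding procedure from
\begin{equation}\label{eq:A}
A_\theta=\{v\in[n]\,:\,|f_v(G,\omega)|\ge\theta\}\,,
\end{equation}
where $\theta>0$ is a constant. On sparse random graphs of large average degree this framework matches the known algorithms: low-degree polynomials reach half of the optimum and no more \cite{GJW24,Wei22,HS25}.

The dense case is expected to be different. The following conjecture was made at the 2024 workshop on low-degree methods at the American Institute of Mathematics \cite{AIM24}, and is recorded by Gamarnik, K{\i}z{\i}lda\u{g} and Warnke \cite[Conjecture 1.1]{GKW25}.
\begin{quote}
\textbf{Conjecture.} \emph{Polynomials of degree $o(\log^2 n)$ cannot find an independent set of size $0.9\log_2 n$ in $\GG(n,1/2)$.}
\end{quote}
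The conjecture asserts hardness at a size where the problem is easy, so the overlap gap arguments used for sparse graphs, which start at half of the optimum, do not apply. The closest results we know of are the following. It is shown in \cite{GKW25} that the greedy algorithm is unstable and that online algorithms cannot reach $(1+\eps)k$; see \cite{DDK26} for hypergraphs. Ma and Schramm \cite{MS25} proved that the hard-core measure on $\GG(n,1/2)$ has disorder chaos, which obstructs stable \emph{sampling}. These results leave open the possibility that some stable algorithm finds a large independent set of its own choosing.

In this paper we prove the conjecture, with $0.9$ replaced by any positive constant. If $f$ has degree $o(\log^2 n)$ and satisfies \eqref{eq:norm}, then
\begin{equation}\label{eq:main}
\frac1k\,\max_{S\text{ independent}}\ \sum_{v\in S}|f_v(G,\omega)|\longrightarrow 0\qquad\text{in probability.}
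\end{equation}
In particular $A_\theta$ whp contains no independent set of size $\eps k$, so the choice of rounding procedure and its computational cost are irrelevant. The latter conclusion holds in $\GG(n,p)$ for every fixed $p\in(0,1)$. The assumption on the degree is optimal, since degree $2k^2$ suffices to reach $(2-\eps)k$ with probability bounded away from zero. Hence the degree needed to reach size $\alpha k$ with non-vanishing probability has order $\log^2 n$ for every $\alpha\in(0,2)$, on both sides of Karp's threshold.

We deduce \eqref{eq:main} from a description of what stable algorithms can output. If flipping each entry of $G$ with probability $k^{-2}$ changes $f$ by little, then $A_\theta$ splits into two sets, each inducing a quasirandom graph of density $1/2$. Every subset of $A_\theta$ of size $\Omega(k)$ therefore has edge density between $1/4-o(1)$ and $3/4+o(1)$. Both constants are attained. For instance, one may fix some vertices and add equally many of their common neighbors.

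Our starting point is the method of El Alaoui and Gamarnik \cite{EG24} for the symmetric binary perceptron, which builds on \cite{EMS22}. They perturb the input at a vanishing rate, show in a planted model that the solutions must move, and use a Fourier estimate to show that the algorithm does not. In their problem the solutions move by a macroscopic distance, and the triangle inequality concludes. Here the perturbation creates only $O(1)$ edges inside an independent set, and deleting $O(1)$ vertices repairs it. We therefore accumulate these small displacements. We flip a pair of vertices chosen from the output and transport the output along this flip. This produces a new stable algorithm with the same four-cycle statistics, whose output is spread over more vertices. We iterate using an energy argument of the kind found in regularity lemmas \cite{FK99}, and we measure quasirandomness by four-cycles as in \cite{CGW89}. A different argument against stable search that avoids overlap gaps was given in \cite{GHLS26} for isolated perceptron solutions.

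Two questions remain. We expect that polynomials of degree $D$ only find independent sets of size $O(\sqrt D)$, for every $D\le k^2$, but our proof does not give this rate. It would also be interesting to treat polynomial threshold functions without the normalization \eqref{eq:norm}, which we use in an essential way.

\section{Instability of independent sets}

In this section we prove the structure theorem in terms of weights on the vertices. We first describe the perturbation. Let $t=k^{-2}$, and let $G_t$ be obtained from $G$ by flipping the sign of each unordered pair independently with probability $t$. We assume that $n$ is large.

All the objects below are sequences, indexed by $n$, of functions of $G$ and of a seed $\omega$ independent of $(G,G_t)$. The seed is never perturbed and is omitted from the notation. Inequalities, products and quotients of vectors are entrywise, with $0/0=0$, and $\|\cdot\|_1$ is the sum of the absolute values of the entries.
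\begin{enumerate}
\item A scalar, vector or array $F$ is \emph{$\ell_1$-stable} if $\E\|F(G)-F(G_t)\|_1\to0$. Within this section we simply say \emph{stable}.
\item A \emph{weight} is a vector $x=x(G)\in[0,1/k]^n$ with $\|x\|_1\le1$.
\end{enumerate}
For a nonnegative vector $x$, let $X$ be the diagonal matrix with diagonal $x$, and put
\[
\lambda(x)=\big\|X^{1/2}GX^{1/2}\big\|_{\op}\,,\qquad
\Lambda(x)=\min_{V\subseteq[n]}\max\big\{\lambda(x\one_V),\,\lambda(x\one_{V^c})\big\}\,.
\]
The function $\lambda$ is homogeneous of degree one. It is also monotone, because decreasing $x$ multiplies the matrix on both sides by a diagonal contraction. Our main structural result is the following.

\begin{theorem}\label{thm:structure}
Every stable weight $x$ satisfies $\lim_{n\to\infty}\E\Lambda(x)=0$.
\end{theorem}

\begin{remark}
The main example is $x=\one_S/k$ for a set $S=S(G)$ of at most $k$ vertices. The theorem then splits $S$ into two parts on which the principal submatrices of $G$ have operator norm $o(k)$. An independent set of size $s$ gives a submatrix of norm $s-1$.
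\end{remark}

It is more convenient to work with the signed four-cycle density
\[
U(x)=\operatorname{tr}\big[(X^{1/2}GX^{1/2})^4\big]=\sum_{v,i,j,l}x_vx_ix_jx_l\,G_{vi}G_{ij}G_{jl}G_{lv}\,.
\]
We have $\lambda(x)^4\le U(x)$, and $|U(x)-U(x')|\le4\|x-x'\|_1$ for weights $x,x'$ on the same graph.

We will verify stability by means of one elementary inequality. Let $u$ be a vector and $s,\zeta$ be numbers with $\|u\|_1\le\zeta$ and $0\le s\le\zeta$, and let $u',s',\zeta'$ satisfy the same conditions. Then
\begin{equation}\label{eq:div}
\Big\|\frac{su}{\zeta}-\frac{s'u'}{\zeta'}\Big\|_1\le\|u-u'\|_1+|s-s'|+|\zeta-\zeta'|\,.
\end{equation}
Indeed, assume $\zeta\ge\zeta'$. The case $\zeta'=0$ is immediate. Otherwise the difference equals
$\frac s\zeta(u-u')+\frac{s-s'}{\zeta}u'+\frac{s'(\zeta'-\zeta)}{\zeta\zeta'}u'$, and we bound the three terms separately.

\paragraph{The planted flip}
For a pair $e=vw$ of distinct vertices, let $G^e$ be the graph $G$ with the sign of $e$ flipped, and write $F^e(G)=F(G^e)$. Sums over $v,w$ will run over ordered pairs of distinct vertices. For an array $a=(a_{vw})$ indexed by such pairs, define
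\[
a^*_{vw}(G)=a_{vw}(G^{vw})\,.
\]
The pair $(G^e,(G_t)^e)$ has the same law as $(G,G_t)$, so $a^*$ is stable if and only if $a$ is. Also, for any functions $\Phi_v$,
\begin{equation}\label{eq:parts}
\E\sum_{v,w}(a^*_{vw}-a_{vw})\Phi_v=\E\sum_{v,w}a_{vw}(\Phi_v^{vw}-\Phi_v)\,.
\end{equation}
We call $a$ a \emph{flow} if $0\le a_{vw}\le k^{-2}$ and $\|a\|_1\le1$. We think of $a_{vw}(G)$ as an amount of mass sent from $(G,v)$ to $(G^{vw},v)$.

A flow chooses which pair to flip after looking at the graph. The first lemma compares this planted perturbation with the oblivious perturbation $G_t$ through a likelihood ratio.

\begin{lemma}\label{lem:flip}
Let $a$ be a stable flow.
\begin{enumerate}
\item[(a)] If $F$ is stable and $\|F\|_1\le1$, then $\E\sum_{v,w}a_{vw}\|F^{vw}-F\|_1\to0$.
\item[(b)] $\E\big|\|a^*\|_1-\|a\|_1\big|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an unordered pair $e=vw$ put $\bar a_e=a_{vw}+a_{wv}\le2t$. As $G_t$ has the law of $G$, the quantity in (a) equals
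\[
\E\sum_e\bar a_e(G_t)\big\|F((G_t)^e)-F(G_t)\big\|_1
=\E\sum_e\bar a_e(G)\big\|F((G_t)^e)-F(G)\big\|_1+o(1)\,.
\]
The error is at most $2\E\|a(G)-a(G_t)\|_1+\E\|F(G)-F(G_t)\|_1$.

Condition on $G$ and the seed. The density of the law of $(G_t)^e$ with respect to that of $G_t$ is $\ell_e$, where $\ell_e=(1-t)/t$ if $G_t$ and $G$ differ at $e$, and $\ell_e=t/(1-t)$ otherwise. The last expectation is thus
\[
\E\big[L\,\|F(G_t)-F(G)\|_1\big]\,,\qquad L=\sum_e\bar a_e(G)\ell_e\,.
\]
The $\ell_e$ are conditionally independent, with mean $1$ and second moment at most $1/t$. Hence $\E L^2\le1+\E\sum_e\bar a_e^2/t\le3$. Since $\E\|F(G_t)-F(G)\|_1^2\le2\E\|F(G_t)-F(G)\|_1\to0$, the Cauchy--Schwarz inequality gives (a).

For (b), let $Y=\|a^*\|_1-\|a\|_1$ and $\chi=\max\{-1,\min\{1,Y\}\}$. Both are stable. By \eqref{eq:parts} and (a),
\[
\E\min\{Y^2,|Y|\}=\E[\chi Y]=\E\sum_{v,w}a_{vw}(\chi^{vw}-\chi)\longrightarrow0\,.
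\]
This implies $\E|Y|\to0$.
\end{proof}

The second lemma says that transport along a stable flow preserves the expected four-cycle density.

\begin{lemma}\label{lem:invariance}
Let $y,\tilde y$ be stable weights and let $a$ be a stable flow such that
\begin{equation}\label{eq:transport}
\tilde y_v-y_v=\sum_{w\ne v}(a^*_{vw}-a_{vw})\qquad\text{for all }v\,.
\end{equation}
Then $\E\|\tilde y\|_1=\E\|y\|_1$ and $\E U(\tilde y)=\E U(y)+o(1)$.
\end{lemma}

\begin{proof}
The first claim is \eqref{eq:parts} with $\Phi_v=1$. For the second, replace the four factors of $y$ in $U(y)$ by $\tilde y$ one at a time. This writes $U(\tilde y)-U(y)$ as a sum of four terms of the form $\sum_v(\tilde y_v-y_v)\Phi_v$, where
\[
\Phi_v=\sum_{i,j,l}y^{(1)}_iy^{(2)}_jy^{(3)}_l\,G_{vi}G_{ij}G_{jl}G_{lv}\,,\qquad y^{(1)},y^{(2)},y^{(3)}\in\{y,\tilde y\}\,.
\]
Flipping a pair $e$ changes the product of the matrix entries only if one of $i,j,l$ is an endpoint of $e$. Such triples have total weight at most $6/k$. Accounting also for the change in the weights,
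\[
|\Phi_v^e-\Phi_v|\le3\|y^e-y\|_1+3\|\tilde y^e-\tilde y\|_1+12/k\,.
\]
By \eqref{eq:parts} and Lemma~\ref{lem:flip}(a), each of the four terms has expectation $o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

The idea is to average $x$ repeatedly along planted flips, until averaging has almost no effect. At that point the weight has a diffuse part and a concentrated part. The diffuse part is quasirandom because it is spread over many more than $\log n$ vertices. The concentrated part is quasirandom because it hardly depends on the signs of its own pairs. We then carry this decomposition back to $x$.

Given a stable weight $x$, define
\[
m_{vw}=x_vx_w\,,\qquad h_v=\sum_{w\ne v}m^*_{vw}\,,\qquad
c_{vw}=\frac{m_{vw}}{k^{-1}+h_v^{vw}}\,,\qquad r_{vw}=\frac{c_{vw}+c^*_{vw}}4\,.
\]
Here $h_v$ is the mass arriving at $(G,v)$ under the flow $m$. The denominator of $c$ prevents mass from accumulating. Indeed $c_{vw}\le1/k$ and, for every $v$,
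\[
\sum_{w\ne v}c_{vw}\le kx_v\|x\|_1\le1\,,\qquad \sum_{w\ne v}c^*_{vw}=\frac{h_v}{k^{-1}+h_v}\le1\,.
\]
Consequently $r^*=r$, $r_{vw}\le1/(2k)$ and $\sum_{w\neq v}r_{vw}\le1/2$. For each value of the seed,
\[
(P\phi)_v=\phi_v+\sum_{w\ne v}r_{vw}(\phi_v^{vw}-\phi_v)
\]
is therefore a symmetric Markov operator on the set of pairs $(G,v)$, with holding probabilities at least $1/2$. Note that $P$ depends on $x$. We set
\[
\T x=\frac{Px}{\max\{1,\|Px\|_1\}}\,,\qquad
\cD(x)=k\,\E\sum_{v,w}c_{vw}(x_v-x_v^{vw})^2\,.
\]
We need two facts about this construction.

\begin{lemma}\label{lem:step}
Let $x$ be a stable weight.
\begin{enumerate}
\item[(a)] $\T x$ is a stable weight and $\E\|\T x\|_1=\E\|x\|_1-o(1)$.
\item[(b)] $k\E\|\T x\|_2^2\le k\E\|x\|_2^2-\cD(x)/4$.
\item[(c)] If $\tilde y,\tilde z$ are stable weights with $\tilde y+\tilde z\le\T x$, then there are stable weights $y,z$ with $y+z\le x$ such that
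\[
\E\|y\|_1=\E\|\tilde y\|_1\,,\qquad \E U(y)=\E U(\tilde y)+o(1)\,,
\]
and likewise for $z$ and $\tilde z$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:split}
Let $x$ be a stable weight and fix $\tau\in(0,1)$. The stable weights $y=(x-\tau/k)_+$ and $z=\min\{x,\tau/k\}$ satisfy
\begin{align}
\E U(y)&\le16\tau+6\tau^{-3}\sqrt{\cD(x)}+o(1)\,,\label{eq:big}\\
\E U(z)&\le8\sqrt\tau\,.\label{eq:small}
\end{align}
\end{lemma}

We first finish the main argument and then prove the two lemmas. Fix $\tau\in(0,1)$ and an integer $J\ge1$, both independent of $n$. By Lemma~\ref{lem:step}(a), the iterates $\T^jx$ for $0\le j\le J$ are stable weights with $\E\|\T^jx\|_1=\E\|x\|_1-o(1)$. Since $k\|x\|_2^2\le1$, Lemma~\ref{lem:step}(b) gives
\begin{equation}\label{eq:energy}
\sum_{j=0}^{J-1}\cD(\T^jx)\le4\,.
\end{equation}
For each $j<J$, split $\T^jx$ by Lemma~\ref{lem:split} and apply Lemma~\ref{lem:step}(c) $j$ times. We obtain weights $y,z$ with $y+z\le x$ and $\E\|x-y-z\|_1=o(1)$. Adding the remainder $x-y-z$ to $z$ changes $\E U(z)$ by $o(1)$. So we may assume that $x=y+z$, with
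\[
\E[U(y)+U(z)]\le16\tau+8\sqrt\tau+6\tau^{-3}\sqrt{\cD(\T^jx)}+o(1)\,.
\]
Let $V=\{v:y_v\ge z_v\}$. Then $x\one_V\le2y$ and $x\one_{V^c}\le2z$, whence $\Lambda(x)^4\le16(U(y)+U(z))$. The error terms are uniform over the finitely many $j<J$. For each $n$, \eqref{eq:energy} provides a $j$ with $\cD(\T^jx)\le4/J$. Therefore
\[
\limsup_{n\to\infty}\E[\Lambda(x)^4]\le16\big(16\tau+8\sqrt\tau+12\tau^{-3}J^{-1/2}\big)\,.
\]
Letting $J\to\infty$ and then $\tau\to0$ proves the theorem.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
(a) The array $b_{vw}=x_vr_{vw}$ is a flow. Since $r^*=r$,
\begin{equation}\label{eq:Px}
(Px)_v-x_v=\sum_{w\ne v}(b^*_{vw}-b_{vw})\,.
\end{equation}
We claim that $b$ is stable. Let $\bar m_{vw}=kx_v^2x_w\le m_{vw}$. The arrays $m$ and $\bar m$ are Lipschitz functions of the weight $x$ for the $\ell_1$ norms, with constants $2$ and $3$. Thus $m,\bar m,m^*,\bar m^*$ and $h$ are stable. Write $4b=b'+b''$ with $b'_{vw}=x_vc_{vw}$ and $b''_{vw}=x_vc^*_{vw}$. Then
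\[
(b')^*_{vw}=\frac{k^{-1}\,\bar m^*_{vw}}{k^{-1}+h_v}\,,\qquad
b''_{vw}=\frac{x_v\,m^*_{vw}}{k^{-1}+h_v}\,.
\]
Apply \eqref{eq:div} to row $v$ of these arrays with $\zeta=k^{-1}+h_v$, taking $(u,s)=(\bar m^*_{v\cdot},k^{-1})$ for the first and $(u,s)=(m^*_{v\cdot},x_v)$ for the second. Summing over $v$ shows that both arrays are stable, and the claim follows.

By \eqref{eq:Px}, $Px$ is stable. So is $\T x$, by \eqref{eq:div} with $u=Px$, $s=1$ and $\zeta=\max\{1,\|Px\|_1\}$. As $P$ is a Markov operator, $0\le Px\le1/k$, and $\T x$ is a weight. Finally \eqref{eq:Px} gives $\|Px\|_1=\|x\|_1+\|b^*\|_1-\|b\|_1$. Hence $\E\|Px\|_1=\E\|x\|_1$ and, by Lemma~\ref{lem:flip}(b),
\[
\E\|Px-\T x\|_1=\E(\|Px\|_1-1)_+\longrightarrow0\,.
\]

(b) The spectrum of $P$ lies in $[0,1]$, so $\E\|\T x\|_2^2\le\E\|Px\|_2^2\le\E\langle x,Px\rangle$. Changing variables from $G$ to $G^{vw}$,
\[
\E\langle x,x-Px\rangle=\frac12\E\sum_{v,w}r_{vw}(x_v-x_v^{vw})^2=\frac14\E\sum_{v,w}c_{vw}(x_v-x_v^{vw})^2=\frac{\cD(x)}{4k}\,.
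\]

(c) Put $\phi=\tilde y/Px$ and $\psi=\tilde z/Px$, and define $y=x\cdot P\phi$ and $z=x\cdot P\psi$. Since $\phi+\psi\le1$, these are weights with $y+z\le x$. Let $a_{vw}=b_{vw}\phi_v^{vw}$. This is a flow, and
\[
a^*_{vw}=\frac{\tilde y_v\,b^*_{vw}}{(Px)_v}\,.
\]
Writing $\rho_v=\sum_{w\neq v}r_{vw}$, we have $(Px)_v=(1-\rho_v)x_v+\sum_{w\neq v}b^*_{vw}$. Thus \eqref{eq:div} applies to each row with $u=b^*_{v\cdot}$, $s=\tilde y_v$ and $\zeta=(Px)_v$, and shows that $a$ is stable. Moreover,
\[
y_v=(1-\rho_v)x_v\phi_v+\sum_{w\ne v}a_{vw}\,,\qquad
\tilde y_v=(1-\rho_v)x_v\phi_v+\sum_{w\ne v}a^*_{vw}\,.
\]
So \eqref{eq:transport} holds. In particular $y$ is stable, and Lemma~\ref{lem:invariance} applies. The argument for $z$ is identical.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
The weights $y$ and $z$ are $1$-Lipschitz functions of $x$, hence stable. The bound \eqref{eq:small} is a maximal inequality that does not use stability; it is proved in Appendix~\ref{app:small}. We turn to \eqref{eq:big}.

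Let $q_{vw}=y_vy_w$, which is a stable flow with $q\le m$. We have
\[
U(y)=\sum_{v,w}G_{vw}\,q_{vw}R_{vw}\,,\qquad R_{vw}=\sum_{i,j}y_iy_j\,G_{wi}G_{ij}G_{jv}\,.
\]
Here $|R_{vw}|\le1$ and, as in the proof of Lemma~\ref{lem:invariance}, $|R^*_{vw}-R_{vw}|\le2\|y^{vw}-y\|_1+8/k$. Flipping $vw$ changes the sign of $G_{vw}$, so
\[
2\E U(y)=\E\sum_{v,w}G_{vw}\big[q_{vw}(R_{vw}-R^*_{vw})+(q_{vw}-q^*_{vw})R^*_{vw}\big]\le\E\|q-q^*\|_1+o(1)\,,
\]
by Lemma~\ref{lem:flip}(a). Each $q_{vw}-q^*_{vw}$ has a symmetric law, and therefore
\begin{equation}\label{eq:drop}
\E U(y)\le\E\sum_{v,w}(q_{vw}-q^*_{vw})_++o(1)\,.
\end{equation}

Call a vertex $v$ \emph{crowded} in a graph if $h_v>\tau^{-2}/k$ there, and \emph{heavy} if $x_v>\tau/(2k)$ there. Put
\[
d_{vw}=k\,|x_v-x_v^{vw}|\cdot\one\{v\text{ is not crowded in }G^{vw}\}\,.
\]
If $v$ is not crowded in $G^{vw}$, then $c_{vw}\ge k\tau^2m_{vw}/2$. Since $\|m\|_1\le1$, Cauchy--Schwarz yields
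\begin{equation}\label{eq:CS}
\E\sum_{v,w}m_{vw}d_{vw}\le\Big(\E\sum_{v,w}m_{vw}d_{vw}^2\Big)^{1/2}\le\tau^{-1}\sqrt{2\cD(x)}\,.
\end{equation}
Only pairs with $q_{vw}>0$ contribute to \eqref{eq:drop}. For these pairs $x_v,x_w>\tau/k$, and at least one of three cases holds.
\begin{enumerate}
\item Neither endpoint is crowded in $G^{vw}$. Then
\[
|q_{vw}-q^*_{vw}|\le k^{-2}(d_{vw}+d_{wv})\le\tau^{-2}m_{vw}(d_{vw}+d_{wv})\,.
\]
\item Some endpoint is neither crowded nor heavy in $G^{vw}$. Then $d_{vw}+d_{wv}\ge\tau/2$, so
\[
q_{vw}\le m_{vw}\le2\tau^{-1}m_{vw}(d_{vw}+d_{wv})\,.
\]
\item In $G^{vw}$, one endpoint is crowded and the other is crowded or heavy.
\end{enumerate}
By \eqref{eq:CS}, the first two cases together contribute at most $4\tau^{-3}\sqrt{2\cD(x)}\le6\tau^{-3}\sqrt{\cD(x)}$.

In the third case we use $q\le m$ and change variables from $G$ to $G^{vw}$. The contribution is at most $\E\sum_{(v,w)\in B}m^*_{vw}$, where $B$ is the set of ordered pairs with one endpoint crowded in $G$ and the other crowded or heavy in $G$. There are at most $2k/\tau$ heavy vertices. If $\|h\|_1\le2$, there are at most $2\tau^2k$ crowded vertices, so $|B|\le16\tau k^2$ and the sum is at most $16\tau$. If $\|h\|_1>2$, the sum is at most
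\[
\|m^*\|_1=\|h\|_1\le2(\|m^*\|_1-1)_+\,.
\]
The right-hand side has expectation $o(1)$, by Lemma~\ref{lem:flip}(b) applied to $m$. This proves \eqref{eq:big}.
\end{proof}

\section{Consequences for stable algorithms and polynomials}

We now return to randomized algorithms $f(G,\omega)\in\R^n$. An algorithm that outputs a set is identified with the indicator vector of that set. We write $G[S]$ for the principal submatrix of $G$ on $S$.

\begin{definition}\label{def:stable}
A sequence of algorithms $f$ is \emph{stable} if it satisfies \eqref{eq:norm} for some constant $\gamma$ and, with $t=k^{-2}$,
\[
\lim_{n\to\infty}\frac1k\,\E\big\|f(G,\omega)-f(G_t,\omega)\big\|_2^2=0\,.
\]
\end{definition}

The two runs share their seed, as is usual for search problems. This differs from the definition for sampling in \cite{EG24}, which compares only the laws of the two outputs.

\begin{theorem}\label{thm:stable}
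Let $f$ be stable, fix $\theta,\eps\in(0,1]$, and let $A_\theta$ be as in \eqref{eq:A}. The following hold whp.
\begin{enumerate}
\item $A_\theta$ has a partition into two sets $A',A''$ with $\|G[A']\|_{\op}\le\eps k$ and $\|G[A'']\|_{\op}\le\eps k$.
\item Every $S\subseteq A_\theta$ with $|S|\ge\eps k$ has edge density in $[1/4-\eps,\,3/4+\eps]$.
\item Every independent set or clique $S\subseteq[n]$ satisfies $\sum_{v\in S}|f_v|\le\eps k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $M\ge1$, and let $u_v=\min\{1,f_v^2\}/(Mk)$ and $x=u/\max\{1,\|u\|_1\}$. By Cauchy--Schwarz,
\[
\E\|u(G)-u(G_t)\|_1\le\frac1{Mk}\Big(\E\|f(G)-f(G_t)\|_2^2\cdot4\gamma k\Big)^{1/2}\longrightarrow0\,.
\]
Together with \eqref{eq:div}, this shows that $x$ is an $\ell_1$-stable weight. By Theorem~\ref{thm:structure} there is a sequence $\delta_n\to0$ such that $\Lambda(x)\le\delta_n$ whp. By a first moment bound, whp no clique or independent set has more than $3k$ vertices. We work on the intersection of these two events with $\{\|f\|_2^2\le Mk\}$, which has probability at least $1-\gamma/M-o(1)$. On it $x=u$. Let $V$ attain the minimum in $\Lambda(x)$.

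Put $A'=A_\theta\cap V$ and $A''=A_\theta\setminus V$. Since $\one_{A_\theta}\le Mk\theta^{-2}x$, both $G[A']$ and $G[A'']$ have norm at most $Mk\theta^{-2}\delta_n=o(k)$. This gives the first claim. For $S\subseteq A_\theta$ with $|S|\ge\eps k$, it follows that
\[
|\langle\one_S,G\one_S\rangle|\le o(k)|S|+2|S\cap A'|\,|S\cap A''|\le\big(\tfrac12+o(1)\big)|S|^2\,.
\]
The edge density of $S$ is $\frac12+\frac{\langle\one_S,G\one_S\rangle}{2|S|(|S|-1)}$, which gives the second claim.

Let $S$ be a clique or an independent set, and let $\sigma=\sum_{v\in S\cap V}x_v$. Testing the matrix in $\lambda(x\one_V)$ against the vector $\sqrt x\,\one_{S\cap V}$ gives $\sigma^2-\sigma/k\le\delta_n\sigma$. Thus $\sigma\le\delta_n+1/k$, and the same bound holds for $S\setminus V$. Hence
\[
\Big(\sum_{v\in S}|f_v|\Big)^2\le\sum_{v\in S}\min\{1,f_v^2\}\cdot\sum_{v\in S}\max\{1,f_v^2\}\le2M(k\delta_n+1)(3+M)k=o(k^2)\,.
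\]
This gives the third claim. As $M$ is arbitrary, the proof is complete.
\end{proof}

\paragraph{Low-degree polynomials}
Write $f(G,\omega)=\sum_H\hat f_H(\omega)\prod_{e\in H}G_e$ for the Fourier expansion of $f$, where $H$ ranges over sets of unordered pairs and $\hat f_H\in\R^n$; see \cite{OD14}. Orthogonality gives the standard estimate
\begin{equation}\label{eq:fourier}
\E\|f(G)-f(G_t)\|_2^2=2\sum_H\big(1-(1-2t)^{|H|}\big)\E\|\hat f_H\|_2^2\le4t\sum_H|H|\,\E\|\hat f_H\|_2^2\,.
\end{equation}
If $f$ has degree $D$ and satisfies \eqref{eq:norm}, the right-hand side is at most $4\gamma D/k$. So $f$ is stable when $D=o(k^2)$, and Theorem~\ref{thm:stable} gives \eqref{eq:main}. This proves the conjecture. The result extends to any constant edge probability.

\begin{corollary}\label{cor:lowdegree}
Fix $p\in(0,1)$, $\gamma>0$ and $\theta,\eps\in(0,1]$. Let $\Gamma$ be the sign matrix of $\GG(n,p)$, and let $f(\Gamma,\omega)$ have degree $o(\log^2n)$ in $\Gamma$, with $\E\|f\|_2^2\le\gamma k$. Then whp the set $\{v:|f_v|\ge\theta\}$ contains no independent set and no clique of $\Gamma$ of size at least $\eps k$.
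\end{corollary}

\begin{proof}
By complementation it suffices to treat independent sets. Generate $\Gamma$ from $G$ as follows, independently over pairs. With probability $\rho=2\min\{p,1-p\}$ set $\Gamma_e=G_e$, and otherwise set $\Gamma_e=\operatorname{sign}(2p-1)$. Once these choices are added to the seed, $f$ is a polynomial of degree $o(k^2)$ in $G$, hence a stable algorithm.

On the event that $A_\theta$ contains an independent set of $\Gamma$ of size $\lceil\eps k\rceil$, select one such set $S$ as a function of $\Gamma$ and the original seed $\omega$. Given $(\Gamma,\omega)$, the signs $G_e$ inside $S$ are independent with mean $-\beta$, where $\beta=\rho/(2-2p)>0$. By Hoeffding's inequality and a union bound, with conditional probability $1-2^{|S|}e^{-\Omega(k^2)}$ every $S'\subseteq S$ with $|S'|\ge|S|/2$ satisfies $\langle\one_{S'},G\one_{S'}\rangle\le-\beta|S'|^2/2$. In that case every partition of $A_\theta$ into two sets has a part on which $G$ has norm at least $\beta\eps k/4$. By the first claim of Theorem~\ref{thm:stable}, this has probability $o(1)$.
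\end{proof}

\begin{remark}
The right-hand side of \eqref{eq:fourier} equals $t\sum_e\E\|f^e-f\|_2^2$. So if a rule $S(G,\omega)$ outputs an independent set whose size is $\Omega(\log n)$ with probability $\Omega(1)$, then
$\sum_e\E|S(G,\omega)\triangle S(G^e,\omega)|=\Omega(\log^3n)$, whatever its running time.
\end{remark}

We end by showing that the degree $o(\log^2n)$ and the constant $3/4$ are both optimal.

\begin{theorem}\label{thm:sharp}
Fix $\alpha\in(0,2)$. There are polynomials satisfying \eqref{eq:norm} of each of the following kinds.
\begin{enumerate}
\item The degree is at most $\alpha^2k^2/2$, and with probability at least $e^{-1}-o(1)$ the output is the indicator of an independent set of size $\lfloor\alpha k\rfloor$.
\item The degree is at most $\alpha k/2$, and whp the output is the indicator of a set of size $(\alpha+o(1))k$ and edge density $3/4+o(1)$.
\end{enumerate}
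\end{theorem}

\begin{proof}
For the first part, let $s=\lfloor\alpha k\rfloor$, let $Z$ be the number of independent sets of size $s$, and let $\mu=\E Z\ge(n2^{-s/2}/s)^s\to\infty$. Two uniformly random $s$-sets share $j$ vertices with probability at most $(s^2/n)^j$. Hence
\[
\frac{\E Z^2}{\mu^2}\le1+\sum_{j=2}^s\Big(\frac{s^2\,2^{(j-1)/2}}{n}\Big)^j=1+o(1)\,.
\]
Let the seed be a family $\mathcal F$ containing each $s$-set independently with probability $1/\mu$, and define
\[
f=\sum_{S\in\mathcal F}\one_S\prod_{e\subseteq S}\frac{1-G_e}2\,.
\]
Given $G$, the number $N$ of nonzero terms is binomial with parameters $Z$ and $1/\mu$. Since $Z/\mu\to1$ in $L^2$, the probability that $N=1$ tends to $e^{-1}$, and $\E\|f\|_2^2\le s\E N^2\le(2+o(1))s$.

For the second part, let $s=\lfloor\alpha k/2\rfloor$. Fix disjoint vertex sets $I$ and $R$ of sizes $s$ and $s2^s$, which is possible as $\alpha<2$. Set $f_v=1$ on $I$, set $f_v=\prod_{i\in I}(1+G_{iv})/2$ on $R$, and set $f_v=0$ elsewhere. Then $f=\one_{I\cup I'}$, where $I'$ is the set of common neighbors of $I$ in $R$. We have $\E\|f\|_2^2=2s$, and $|I'|=(1+o(1))s$ whp. All pairs between $I$ and $I'$ are edges. Given $I'$, the signs inside $I$ and inside $I'$ are independent and uniform. The edge density is therefore $3/4+o(1)$ whp. Replacing $G$ by $-G$ gives density $1/4+o(1)$.
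\end{proof}

\appendix
\section{The four-cycle density of a diffuse weight}\label{app:small}

Here we prove \eqref{eq:small} for any weight $z\le\tau/k$. For $i\in[n]$ let $\xi^{(i)}$ be the vector with entries $G_{iv}z_v$, $v\in[n]$. Then
\[
U(z)=\sum_{i,j}z_iz_jG_{ij}\,\langle\xi^{(j)},G\xi^{(i)}\rangle\le\max_{i,j}\big|\langle\xi^{(j)},G\xi^{(i)}\rangle\big|\,.
\]
Let $N=\lceil k/\tau\rceil\le2k/\tau$, and let $\Sigma$ be the set of vectors in $\{-1,0,1\}^n$ with at most $N$ nonzero entries. The convex hull of $\Sigma$ is $\{\xi:\|\xi\|_\infty\le1,\ \|\xi\|_1\le N\}$, which contains every $(k/\tau)\xi^{(i)}$. Since $\Sigma=-\Sigma$,
\[
U(z)\le\frac{\tau^2}{k^2}\max_{\xi,\xi'\in\Sigma}\langle\xi,G\xi'\rangle\,.
\]
For fixed $\xi,\xi'\in\Sigma$, the variable $\langle\xi,G\xi'\rangle=\sum_{v<w}G_{vw}(\xi_v\xi'_w+\xi_w\xi'_v)$ is a Rademacher sum whose squared coefficients add up to at most $2N^2$. There are at most $(2n+1)^{2N}$ pairs $\xi,\xi'$, and $\ln(2n+1)\le k$ for large $n$. The sub-Gaussian maximal inequality gives
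\[
\E U(z)\le\frac{\tau^2}{k^2}\sqrt{2\cdot2N^2\cdot2Nk}\le8\sqrt\tau\,.
\]

\end{document}
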